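\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deftn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}\newcommand{\A}{\mathcal A}
\newcommand{\ML}{\mathcal{ML}}\newcommand{\PML}{\mathcal{PML}}
\newcommand{\ep}{\epsilon}\newcommand{\la}{\lambda}\newcommand{\si}{\sigma}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tw}{tw}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Cohomological obstructions to smoothing the Thurston boundary}
\author{Claude}
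\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group of a surface $S_{g,n}$ acts on the sphere of projective measured laminations by piecewise projective homeomorphisms. We ask whether this action becomes $C^1$ in some other system of charts. We show that it does not, even on a subgroup of finite index, whenever $3g-3+n\ge3$. This includes every closed surface of genus at least $2$. The same holds for the Torelli group and the Johnson kernel in genus at least $5$, and for the handlebody group in genus at least $3$. As in the work of Bestvina--Church--Souto and Tshishiku on Nielsen realization, the obstruction comes from the flat bundle defined by derivatives at a fixed point. The new ingredient is a comparison of Pontryagin classes over a compactified moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, and assume that its \emph{complexity} $\xi=3g-3+n$ is positive. Let $\Mod(S)$ be its mapping class group, whose elements may permute the punctures. Write $\ML\cong\R^{2\xi}$ for the space of compactly supported measured laminations, and $\PML\cong S^{2\xi-1}$ for its projectivization. Thurston \cite{thurston} used this sphere to compactify Teichm\"uller space. In train track charts, $\Mod(S)$ acts on it by piecewise projective maps, and in particular by bi-Lipschitz maps.

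\begin{prob}\label{prob}
Let $\Gamma<\Mod(S)$. Is there a $C^1$ structure on the topological manifold $\PML$ for which $\Gamma$ acts by diffeomorphisms?
\end{prob}

\noindent If so, we call $\Gamma$ \emph{smoothable}. The $C^1$ structure need not have any relation to train track charts.

When $\xi=1$ the action is the projective action on $\R P^1$, which is smooth. For larger $\xi$ the natural charts are not smoothly compatible, and Bonahon \cite{bonahon} developed a substitute for differential calculus on $\ML$. This does not answer Problem \ref{prob}, because a piecewise linear action can be smooth in other coordinates. Ghys--Sergiescu \cite{gs} showed that this happens for Thompson's group $T$. For piecewise projective groups where it does not happen, see Bonatti--Lodha--Triestino \cite{blt}.

Smoothing problems for mapping class groups have been studied mostly on the circle. Parwani \cite{parwani} and Mann--Wolff \cite{mw} ruled out $C^1$ actions of the full group in large enough genus. Subgroups of finite index are harder, since they need not contain torsion or braid relations. For these, Baik--Kim--Koberda \cite{bkk} ruled out faithful $C^2$ actions, and Kim--Koberda--Rivas \cite{kkr} ruled out faithful $C^{1+\alpha}$ actions. In higher dimensions, Souto \cite{souto} showed that in large genus the action on the unit tangent bundle of $S$ is not homotopic to a smooth action. Kloeckner \cite{kloeckner} showed that the visual compactification of a higher rank symmetric space has no differentiable structure invariant under its isometry group. We know of no earlier answer to Problem \ref{prob} for subgroups of finite index on any surface with $\xi\ge2$.

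\subsection{Results}

\begin{thm}\label{thm:main}
If $\xi\ge3$, then no finite index subgroup of $\Mod(S)$ is smoothable. In particular this holds for every closed surface of genus $g\ge2$.
\end{thm}

It follows that the Thurston compactification has no invariant structure of a $C^1$ manifold with boundary, for any such subgroup.

The obstruction is carried by a small subgroup. A \emph{five-holed sphere} in $S$ is a component $X\cong S_{0,5}$ of the complement of a nonempty multicurve. Let $\Pi_X<\Mod(S)$ be generated by the Dehn twists about the curves that lie in $X$ or border it.

\begin{thm}\label{thm:five}
Let $X$ be a five-holed sphere in $S$. No finite index subgroup of $\Pi_X$ is smoothable.
\end{thm}

\begin{cor}\label{cor:sub}
Let $S$ be closed of genus $g$. If $g\ge5$, no finite index subgroup of the Torelli group or of the Johnson kernel is smoothable. If $g\ge3$, no finite index subgroup of the handlebody group is smoothable.
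\end{cor}

We prove these three statements also with $\ML\setminus\{0\}$ in place of $\PML$. In large genus, differentiability already fails at one point.

\begin{thm}\label{thm:point}
Let $S$ be closed of genus $g\ge8$, and let $c$ be a nonseparating curve. There is no topological chart of $\PML$ at $[c]$ in which a finite index subgroup of the stabilizer of $c$ acts by maps differentiable at $[c]$.
\end{thm}

For the full group there is an elementary argument based on the braid relation, which may be known to experts.

\begin{prop}\label{prop:full}
The group $\Mod(S)$ is smoothable if and only if $\xi=1$.
\end{prop}

Among subgroups of finite index, this leaves only proper subgroups for the two surfaces $S_{0,5}$ and $S_{1,2}$. Our method does not decide that case.

\vspace{.1in}
\noindent{\bf Methods of Proof.} We use an idea of Bestvina--Church--Souto \cite{bcs}, in the form given to it by Tshishiku \cite{tshishiku}. If a group is differentiable at a fixed point, then its derivatives define a flat vector bundle. When the topology of the action identifies this bundle with a tangent bundle, Novikov's theorem and Chern--Weil theory force the Pontryagin classes of that tangent bundle to vanish. Tshishiku applied this to point-pushing on nonpositively curved manifolds. Here the fixed point is a curve $c$, and we obtain:
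\begin{itemize}
\item[($*$)] If the stabilizer of $c$ is differentiable at $[c]$, then over its classifying space the cotangent bundle of Teichm\"uller space is topologically isomorphic to a flat vector bundle.
\end{itemize}
The first Pontryagin class of the cotangent bundle is the Miller--Morita--Mumford class $\kappa_2$, and Theorem \ref{thm:point} follows.

This cannot prove Theorems \ref{thm:main} and \ref{thm:five}. The class $\kappa_2$ vanishes for $g\le3$ \cite{looijenga}, and the moduli space of $S_{0,5}$ has no cohomology in degree $4$. We therefore compactify, in three steps.
\begin{enumerate}
\item[(i)] A Dehn twist fixes a topological hypersurface. We deduce that its derivative is unipotent. The flat bundle then extends over the compactification, with $p_1=0$.
\item[(ii)] The cotangent bundle also extends. On the compactified moduli space of $S_{0,5}$ its Pontryagin number is $1$.
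\item[(iii)] The two extensions have the same Pontryagin numbers. To see this we arrange that the isomorphism in ($*$) extends on the fixed hypersurfaces, and show that this is enough.
\end{enumerate}

\noindent{\it Remark.} Step (iii) is the main difference from \cite{bcs,tshishiku}. The fixed hypersurfaces need not be smooth in the hypothetical $C^1$ structure, so one cannot restrict the tangent bundle to them. The extensions in (i) and (ii) are topological versions of Deligne's canonical extension and of the logarithmic cotangent bundle. The vanishing in (i) is well known in the holomorphic setting; see \cite[Appendix B]{ev}.

\vspace{.1in}
\noindent{\bf Structure of the paper.} Section \ref{sec:ml} describes the action and the derivatives of Dehn twists. Section \ref{sec:micro} contains three lemmas on microbundles. In Section \ref{sec:moduli} we build the compactification and compute the two Pontryagin classes. Sections \ref{sec:compare} and \ref{sec:construction} carry out Step (iii). The theorems are proved in Section \ref{sec:proofs}, and Proposition \ref{prop:full} in Section \ref{sec:full}.

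\section{The action on measured laminations}\label{sec:ml}

\subsection{Laminations and twist flows} A \emph{curve} is an isotopy class of essential, nonperipheral simple closed curves. For a curve $a$, let $T_a$ be the Dehn twist, and put
\[H_a=\{\la\in\ML: i(\la,a)=0\}.\]
Let $\T$ be the Teichm\"uller space of complete finite area hyperbolic structures on $S$, and let $\ell_\la:\T\to\R$ be the length of $\la\in\ML$. We use four standard facts. General references are \cite{fm,ivanov,ph}.
\begin{enumerate}
\item[(L1)] A pants decomposition gives Dehn--Thurston coordinates $\ML\cong\prod_e(\R^2/\pm1)$, with one factor $\pm(m_e,t_e)$ for each pants curve $e$. Here $|m_e|=i(\la,e)$, and if $m_e=0$ then $|t_e|$ is the weight of $e$ in $\la$. Hence, if $\la$ gives positive weight to each curve of a multicurve $\si$, the sets $H_a$ with $a\in\si$ are distinct coordinate hyperplanes in a topological chart at $\la$.
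\item[(L2)] $T_a$ fixes $H_a$ pointwise. If $\la\notin H_a$, then $T_a^j\la\to\infty$ in $\ML$ and $[T_a^j\la]\to[a]$ in $\PML$ as $|j|\to\infty$.
\item[(L3)] Let $\tw_a^t$ be the Fenchel--Nielsen twist flow on $\T$, normalized so that $\tw_a^1=T_a$. It preserves $\ell_\la$ for all $\la\in H_a$. The flows of disjoint curves commute, and $h\tw_a^th^{-1}=\tw_{ha}^t$ for $h\in\Mod(S)$.
\item[(L4)] For $Y\in\T$, the map
\[\Delta_Y:\ML\to T^*_Y\T,\qquad \la\mapsto (d\ell_\la)_Y,\]
is a homeomorphism \cite[Theorem 5.1]{stretch}. It is jointly continuous in $(Y,\la)$ \cite{kerckhoff}, and it is $\Mod(S)$-equivariant.
\end{enumerate}
Since $\Mod(S)$ preserves the orientation of $\T$, (L4) shows that it preserves the orientations of $\ML$ and $\PML$.

From now on $P$ denotes either $\PML$ or $\ML\setminus\{0\}$. We write $[\la]$ for the point of $P$ given by $\la\ne0$, and $[H_a]$ for the set of points given by $H_a$.

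\subsection{Derivatives of twists}

\begin{lem}\label{lem:unipotent}
Assume $\xi\ge2$, and fix a $C^1$ structure on $P$. Let $h\in\Mod(S)$ act by a diffeomorphism. Suppose that $h$ fixes $H_a$ pointwise and that some power of $h$ is a nontrivial power of $T_a$. Then for every $y\in[H_a]$, the map $dh_y-I$ has rank at most one and square zero.
\end{lem}

\begin{proof}
Suppose the rank is at least two. In a chart at $y$, two components of $h-\mathrm{id}$ have independent differentials. So near $y$ the fixed set of $h$ lies in a submanifold of codimension two. But if $y=[\la]$, then by (L1) the fixed set contains a topological hypersurface through $[\la+\delta a]$ for every $\delta>0$. This contradicts invariance of domain.

Next suppose that $y\ne[a]$ and that $dh_y$ has an eigenvalue of modulus different from $1$. The Hadamard--Perron theorem, applied to $h$ or $h^{-1}$, gives a point $p\ne y$ whose forward or backward orbit converges to $y$. This contradicts (L2). So the eigenvalues have modulus $1$ when $y\ne[a]$. As $\xi\ge2$, the point $[a]$ is not isolated in $[H_a]$, and the same holds at $[a]$ by continuity.

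By the first paragraph, all eigenvalues but one equal $1$. The last is real, has modulus $1$, and is positive because $h$ preserves orientation. A nilpotent map of rank at most one has square zero.
\end{proof}

\section{Microbundles and flat bundles}\label{sec:micro}

We use Milnor's topological microbundles \cite{milnor}. Rational Pontryagin classes extend from vector bundles to microbundles and depend only on the stable isomorphism class. This is a form of Novikov's theorem; see \cite{ks} and \cite[Section 3]{tshishiku}. By Chern--Weil theory these classes vanish for flat vector bundles. Cohomology has rational or real coefficients throughout.

The first lemma is the blow-up argument of \cite{bcs,tshishiku}, stated for germs.

\begin{lem}\label{lem:linearize}
Let $G$ act on the germ of $\R^N$ at $0$ by homeomorphisms that fix $0$ and are differentiable there. Over any manifold with fundamental group $G$, the associated microbundle is isomorphic to the flat vector bundle given by the derivatives.
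\end{lem}

\begin{proof}
Let $h\in G$ act by $(t,v)\mapsto(t,h(tv)/t)$ for $0<t\le1$, and by $(0,v)\mapsto(0,dh_0v)$. This is an action by homeomorphisms on the germ of $[0,1]\times\R^N$ along $[0,1]\times0$. It defines a microbundle over the product of the base with $[0,1]$, and the restrictions to the two ends are isomorphic.
\end{proof}

A \emph{family of germs} over a compact space $K$ is a homeomorphism between neighborhoods of $K\times0$ in $K\times\R^N$ that fixes $K\times0$ and commutes with the projection to $K$. We allow the neighborhoods to shrink.

\begin{lem}\label{lem:codim1}
Let $(\gamma_u)$ be a family of germs over $S^m$ that fix $\R^{N-1}$ pointwise and preserve its two sides. It extends to a family over $D^{m+1}$ with the same properties.
\end{lem}

\begin{proof}
This is an Alexander trick. Use coordinates $(y,t)\in\R^{N-1}\times(-1,1)$. Over the point $(1-r)u$ of the ball, take the identity where $|t|\le r$, and take
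\[(y,t)\mapsto\gamma_u(y,t\mp r)\pm(0,r)\]
where $\pm t\ge r$.
\end{proof}

\begin{lem}\label{lem:codim2}
Let $\zeta$ be the microbundle over $S^4$ clutched by a family of germs over $S^3$ that fix $\R^{N-2}$ pointwise. Then $p_1(\zeta)=0$.
\end{lem}

\begin{proof}
Near the zero section, the total space $Q$ of $\zeta$ is a manifold of dimension $N+4\ge6$. It contains a neighborhood of $S^4\times0$ in $S^4\times\R^{N-2}$ as a locally flat submanifold of codimension two. Kirby--Siebenmann \cite{ks2} proved that such a submanifold has a normal $\R^2$-bundle whenever the ambient dimension is not $4$. Call it $\nu$. Restricting the tangent microbundle of $Q$ to $S^4$ gives
\[TS^4\oplus\zeta\cong TS^4\oplus\R^{N-2}\oplus\nu|_{S^4}.\]
Every $\R^2$-bundle over $S^4$ is trivial, so $\zeta$ is stably trivial.
\end{proof}

\section{A compactified moduli space}\label{sec:moduli}

Fix a five-holed sphere $X\subset S$, and write $\Pi=\Pi_X$. Let $B\neq\emptyset$ be the set of curves that border $X$. Let $\A$ be the union of $B$ with the set of curves in $X$. The twists about $B$ generate a central subgroup $\Z^B<\Pi$, with quotient the pure mapping class group $\PMod(S_{0,5})$. In particular $\Pi$ is finitely generated and torsion-free. For a multicurve $\si\subset\A$, let $\Z^\si<\Pi$ be the group generated by its twists.

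\subsection{Admissible subgroups} A normal subgroup $G<\Pi$ of finite index is \emph{admissible of level $k$} if $G\cap\Z^\si=k\Z^\si$ for every multicurve $\si\subset\A$. For example, $\Pi$ is admissible of level $1$.

\begin{lem}\label{lem:admissible}
Every finite index subgroup of $\Pi$ contains an admissible subgroup.
\end{lem}

\begin{proof}
We first show that $\Z^\si\to H_1(\Pi;\Z)$ is split injective. It suffices to treat a maximal multicurve $\si=B\cup\{a,a'\}$.

Let $\bar X$ be the compact sphere with five boundary circles. Then $\Pi$ is the quotient of $\Mod(\bar X)$ by the following relations \cite[Section 3.6]{fm}: a boundary twist corresponding to a puncture of $S$ is trivial, and two boundary twists corresponding to the same curve of $B$ are equal. Given a boundary circle, cap two of the others by discs and two by punctured discs. This defines a homomorphism $\Mod(\bar X)\to\Z$ that is $1$ on the given boundary twist and $0$ on the other four. For $b\in B$, add these homomorphisms over the one or two circles corresponding to $b$. The sum descends to $\Pi$. It is $1$ on $T_b$ and $0$ on the other twists about $B$.

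The curves $a$ and $a'$ cut off disjoint pairs of holes. Filling in one of the holes cut off by $a'$ gives a homomorphism $\Pi\to\PMod(S_{0,4})\cong F_2$. It kills $T_{a'}$ and $\Z^B$, and it sends $T_a$ to a basis element. So there is a homomorphism $\Pi\to\Z$ that is $1$ on $T_a$ and $0$ on the other twists about $\si$. The same holds for $a'$. Together these homomorphisms restrict to an isomorphism on $\Z^\si$.

Now let $G_1$ be a normal subgroup of index $k$ inside the given subgroup. Its intersection with the kernel of $\Pi\to H_1(\Pi;\Z/k)$ is admissible of level $k$.
\end{proof}

\subsection{The compactification} By the collar lemma, we may fix $\ep>0$ so that simple closed geodesics of length at most $3\ep$ never cross. Choose a pants decomposition of the part of $S$ outside $X$. The Fenchel--Nielsen coordinates of its interior curves are functions on $\T$, which we call the \emph{outer coordinates}. They are invariant under $\Pi$ and under the flows $\tw_a$, $a\in\A$. Fix a value for each of them. Let $\wt W\subset\T$ be the set where they take these values and where
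\[\ell_a\ge\ep\quad(a\in\A),\qquad \ell_b\le2\ep\quad(b\in B).\]
We will often use the following observation. Over $\wt W\cap\{\ell_a\le2\ep\}$, the flow $\tw_a$ preserves $\wt W$ and preserves every function $\min(\ell_e,3\ep)$. Indeed, a curve $e$ either is disjoint from $a$ and keeps its length, or crosses $a$ and stays longer than $3\ep$.

Let $G$ be admissible of level $k$. By Mumford's compactness theorem, $W=\wt W/G$ is a compact manifold with corners. For $a\in\A$, put $F_a=\wt W\cap\{\ell_a=\ep\}$. Define $\wh W$ to be the quotient of $W$ obtained by collapsing the orbits of $\tw_a$ in $F_a$, for every $a$. This is a symplectic cut in the sense of Lerman \cite{lerman}.

We describe charts. Let $Y\in\wt W$, and let $\si=\{a\in\A:\ell_a(Y)=\ep\}$. Suppose $h\in G$ sends $Y$ into its orbit under the flows of $\si$. Then $h$ preserves $\si$. It also preserves each component of $X\setminus\si$ and each hole of that component, since it preserves the holes of $X$. On each component it is represented by an isometry. An orientation-preserving isometry of a sphere with at least three holes that preserves each hole is trivial. So $h$ is a multitwist, and admissibility gives $h\in k\Z^\si$.

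Take Fenchel--Nielsen coordinates $(\ell_a,\theta_a)_{a\in\si}$ and $y$ on $\wt W$, where $\tw_a^t$ adds $t$ to $\theta_a$. By the last paragraph and proper discontinuity,
\begin{equation}\label{eq:chart}
z_a=\sqrt{\ell_a-\ep}\;e^{2\pi i\theta_a/k}\quad(a\in\si)\qquad\text{and}\qquad y
\end{equation}
are coordinates on $\wh W$ near the image of $Y$. A change of Fenchel--Nielsen coordinates commutes with the flows of $\si$. It therefore multiplies $z_a$ by a smooth function of $y$ and the $|z_e|^2$, and it changes $y$ by a smooth function of the same variables. So $\wh W$ is a smooth manifold, apart from its boundary faces $\ell_b=2\ep$, which play no role.

The image $D_a$ of $F_a$ is a submanifold of codimension two, given by $z_a=0$. It depends only on the $G$-orbit of $a$. These submanifolds have normal crossings, and $W\to\wh W$ is the passage to polar coordinates around them. Put
\[Z_G=\bigcap_{b\in B}D_b.\]
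This is a closed $4$-manifold. We orient it by the Fenchel--Nielsen coordinates of $X$.

\subsection{Twist bundles}

\begin{deftn}
A \emph{twist bundle} is a smooth $G$-equivariant vector bundle $V$ over $\wt W$, together with a linear lift of each flow $\tw_a$, $a\in\A$, over $\{\ell_a\le2\ep\}$. We require that the lifts commute, that $G$ permutes them, and that the lift of $\tw_a^k$ is the action of $T_a^k$.
\end{deftn}

Dividing by $G$, and by the lifted flows over the faces $F_a$, gives a smooth vector bundle $\wh V$ over $\wh W$. Its local frames in a chart \eqref{eq:chart} are the frames of $V$ invariant under the flows of $\si$. There are two examples.

The first is $V_{\cot}=T^*\T|_{\wt W}$, with the flows lifted by their derivatives.

For the second, let $\rho:G\to\GL(E)$ be a real representation such that $\rho(T_a^k)$ is unipotent for every $a\in\A$. Put $L_a=\frac1k\log\rho(T_a^k)$. These maps are nilpotent, they commute for disjoint curves, and $L_{ha}=\rho(h)L_a\rho(h)^{-1}$. Let $V_\rho=\wt W\times E$, with flows
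\[(Y,v)\mapsto(\tw_a^tY,\ e^{tL_a}v).\]

\begin{prop}\label{prop:flat}
$p_1(\wh V_\rho)=0$.
\end{prop}

\begin{proof}
Cover $\wh W$ by charts \eqref{eq:chart} on which the curves of $\si$ are shorter than $2\ep$. On such a chart, $\exp(\sum_{a\in\si}\theta_aL_a)$ is a frame of $\wh V_\rho$. Take the connection that makes this frame parallel. Away from the $D_a$, it equals $d-\sum_{a\in\si}L_a\,d\theta_a$ in the flat trivialization.

Patch these connections by a partition of unity. Locally, away from the $D_a$, the result is $d-\sum L_a\alpha_a$, where the $\alpha_a$ are scalar $1$-forms and the sum is over curves shorter than $2\ep$. These curves are disjoint, so the $L_a$ that occur commute. The curvature is $\Omega=-\sum L_a\,d\alpha_a$, and $\tr(L_aL_e)=0$ for all $a,e$ in the sum. Hence $\tr\Omega$ and $\tr(\Omega\wedge\Omega)$ vanish on a dense set, and so everywhere.
\end{proof}

\begin{prop}\label{prop:cot}
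$\langle p_1(\wh V_{\cot}),[Z_G]\rangle\ne0$.
\end{prop}

\begin{proof}
The natural map $Z_G\to Z_\Pi$ is a branched covering of positive degree, and $\wh V_{\cot}$ pulls back under it. So assume $G=\Pi$, and write $Z=Z_\Pi$.

\vspace{.05in}
\noindent\underline{Step 1.} \emph{Reduction to $X$.} Let $\T_X$ be the Teichm\"uller space of $X$ with cusps at the punctures of $S$ and boundary length $\ep$ at the other holes. Let $M$ be the quotient of its $\ep$-thick part by $\PMod(S_{0,5})$. Then $M$ is a classifying space for that group, so $\chi(M)=2$. The manifold $Z$ is obtained from $M$ by collapsing twist circles. Let $\Lambda$ be the bundle over $Z$ obtained from the tangent bundle of $\T_X$ by the same collapse.

Over $\bigcap_{b\in B}F_b$, the tangent bundle of $\T$ has an invariant filtration with three quotients. The first is framed by the twist fields of $B$. The second is the pullback of $T\T_X$. The dual of the third is framed by the $d\ell_b$ and the differentials of the outer coordinates. These frames are invariant under $\Pi$ and under the flows. Thus $\wh V_{\cot}|_Z$ is stably isomorphic to $\Lambda$.

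The Weil--Petersson form on $\T_X$ is $\sum\ell_a\,d\ell_a\wedge d\theta_a$ in any Fenchel--Nielsen coordinates, up to a constant \cite{wolpert,mirzakhani}. It is invariant under the flows. So $\Lambda$ is a symplectic bundle, and it has Chern classes. This form also orients $Z$ and the surfaces $C_a=D_a\cap Z$, where $a$ is a curve in $X$.

\vspace{.05in}
\noindent\underline{Step 2.} \emph{The intersection form.} There are ten surfaces $C_a$, one for each pair of holes. Each is a sphere, obtained by collapsing the three boundary circles of the thick part of the moduli space of $S_{0,4}$. Two of them meet exactly when the pairs of holes are disjoint. They then meet once, positively. The incidence graph is the Petersen graph.

A transverse push-off of $C_a$ gives the relation $\sum_e(C_a\cdot C_e)[T_e]=0$ in $H_1(M;\Q)$, because the meridian of $C_e$ is a twist circle. By the lantern relation, the twists of the three neighbors of $a$ sum to $[T_a]$. Also $[T_a]\ne0$, by the proof of Lemma \ref{lem:admissible}. Hence $C_a\cdot C_a=-1$.

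The Gram matrix of the $C_a$ is therefore $A-I$, where $A$ is the adjacency matrix of the Petersen graph. The eigenvalues of $A$ are $3,1,-2$, with multiplicities $1,5,4$. So $A-I$ has rank $5$. Since twists generate $\pi_1M$, we have $b_1(Z)=0$. Counting strata gives $\chi(Z)=2-10+15=7$. Thus $b_2(Z)=5$, and the $C_a$ span $H_2(Z;\Q)$.

\vspace{.05in}
\noindent\underline{Step 3.} \emph{Chern numbers.} Patch the local fields $\sum_{a\in\si}\partial/\partial\ell_a$ by a partition of unity on $Z$. This gives a vector field on $M$ that points inward and is twist invariant on the boundary. It descends to a section of $\Lambda$ with no zeros on the $C_a$. By the Poincar\'e--Hopf theorem, $\langle c_2(\Lambda),[Z]\rangle=\chi(M)=2$.

Along $C_a$, the twist field of $a$ is a nowhere zero section of $\Lambda$ whose symplectic orthogonal is $\ker d\ell_a$. So $\Lambda|_{C_a}$ is the sum of a trivial complex line and the analogue of $\Lambda$ for $S_{0,4}$. Poincar\'e--Hopf now gives $\langle c_1(\Lambda),[C_a]\rangle=-1$.

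We have $C_a\cdot\sum_eC_e=2$ for every $a$. So $c_1(\Lambda)$ is Poincar\'e dual to $-\frac12\sum_eC_e$, and its square is $\frac14\cdot10\cdot2=5$. Finally,
\[\langle p_1(\Lambda),[Z]\rangle=\langle c_1(\Lambda)^2-2c_2(\Lambda),[Z]\rangle=5-4=1.\qedhere\]
\end{proof}

\section{Bundles that agree along hypersurfaces}\label{sec:compare}

A microbundle isomorphism between twist bundles descends to $\wh W$ if it commutes with the flows over the faces. For the purpose of comparing $p_1$, it is enough that it do so on hypersurfaces. In the next statement, all subsets are germs along the zero section.

\begin{prop}\label{prop:compare}
Let $V,V'$ be twist bundles of rank $N$, and let $f:V\to V'$ be a $G$-equivariant isomorphism of microbundles. Suppose there are subsets $K_a\subset V|_{F_a}$, for $a\in\A$, which are permuted by $G$ and satisfy the following.
\begin{enumerate}
\item[(a)] The pair $(V|_{F_a},K_a)$ is locally trivial, with fiber the germ of $(\R^N,\R^{N-1})$ at $0$.
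\item[(b)] $K_a$ is invariant under the flow of $a$, and $f|_{K_a}$ commutes with this flow.
\item[(c)] Over $F_a\cap F_e$, for $a\ne e$, the set $K_a\cap K_e$ is invariant under the flows of $a$ and $e$. In each fiber it is locally flat of codimension two.
\end{enumerate}
Then $\langle p_1(\wh V),[Z_G]\rangle=\langle p_1(\wh V'),[Z_G]\rangle$.
\end{prop}

\begin{proof}
Perturb the inclusion of $Z=Z_G$ to a map $Z\to\wh W$ that is transverse to all the $D_a$ and their intersections. The preimage of $\bigcup D_a$ is a union of closed surfaces with finitely many transverse double points. There are no triple points, since triple intersections have codimension six.

Let $Z_0$ be the fiber product of $Z$ and $W$ over $\wh W$. It is a compact $4$-manifold with corners. Each face is a circle bundle over a compact surface $\Sigma$, and the circles are twist orbits. The faces meet along tori, one for each double point. Attach to each face the associated disc bundle over $\Sigma$. The result has one boundary component
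\[(D^2\times S^1)\cup(S^1\times D^2)=S^3\]
for each double point. Fill these in with balls to get a closed manifold $Z^+$. Collapsing the discs and the balls gives a map $Z^+\to Z$ of degree one.

Pull back $\wh V$ and $\wh V'$ to $Z^+$. Over $Z_0$, the map $f$ is a microbundle isomorphism between them. Over each disc bundle, both are pulled back from $\Sigma$. Over each ball, both are identified with their fibers at the double point.

\vspace{.05in}
\noindent\underline{Step 1.} \emph{Extension over the disc bundles.} By (a) and (b), $K_a$ descends to a locally trivial family of hypersurfaces over $\Sigma$, and the restriction of $f$ to it is constant along each circle. We extend $f$ so that this restriction is constant along each disc.

Triangulate $\Sigma$ finely, and proceed by induction on simplices $\tau$. Trivialize the disc bundle and the pair $(V,K_a)$ over $\tau$. The isomorphism $f_{y,u}$ is already defined for $(y,u)\in\partial(\tau\times D^2)$. The germs
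\[f_{y,1}^{-1}\circ f_{y,u}\]
fix $\R^{N-1}$ pointwise. They preserve its sides, because the parameter sphere is connected and they are the identity for $u=1$. Lemma \ref{lem:codim1} extends them over $\tau\times D^2$. Composing with $f_{y,1}$ gives the required extension of $f$.

\vspace{.05in}
\noindent\underline{Step 2.} \emph{The double points.} Consider a double point of $D_a$ and $D_e$. By (b) and (c), $K_a\cap K_e$ defines a single locally flat germ $K$ of codimension two in the fiber of $\wh V$ there, and $f|_K$ is constant over the torus. By Step 1, $f|_K$ is constant over the whole $3$-sphere. So, for a basepoint $u_0\in S^3$, the family $f_{u_0}^{-1}\circ f_u$ fixes $K$ pointwise. By Lemma \ref{lem:codim2}, the microbundle $\zeta$ over $S^4$ that it clutches has $p_1(\zeta)=0$.

The two bundles over $Z^+$ are isomorphic outside the balls. The difference of their Pontryagin numbers is thus a signed sum of the numbers $\langle p_1(\zeta),[S^4]\rangle$, and it vanishes.
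\end{proof}

\section{Main construction}\label{sec:construction}

\begin{prop}\label{prop:construct}
Let $G<\Pi$ be admissible, and suppose $P$ has a $C^1$ structure for which $G$ acts by diffeomorphisms. Then there is a representation $\rho'$ of $G$, with every $\rho'(T_a^k)$ unipotent, such that $V=V_{\cot}$ and $V'=V_{\rho'}$ satisfy the hypotheses of Proposition \ref{prop:compare}.
\end{prop}

\begin{proof}
Choose $c\in B$. The point $x=[c]$ is fixed by $G$, and it lies in $[H_a]$ for every $a\in\A$. Let $\rho$ be the representation of $G$ on $E=T_xP$. By Lemma \ref{lem:unipotent}, each $\rho(T_a^k)$ is unipotent. Define $L_a$ as in Section \ref{sec:moduli}.

\vspace{.05in}
\noindent\underline{Step 1.} \emph{Equivariant charts at $x$.} Choose a $C^1$ map $\psi:P\to E$ with $\psi(x)=0$ and $d\psi_x=I$. Choose a continuous function $\beta\ge0$ on $\wt W$, with compact support, such that $\sum_{h\in G}\beta(h^{-1}Y)=1$. For $Y\in\wt W$ put
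\[\Psi_Y=\sum_{h\in G}\beta(h^{-1}Y)\,\rho(h)\circ\psi\circ h^{-1}.\]
These are $C^1$ maps $P\to E$, and they depend continuously on $Y$ in the $C^1$ topology on compact sets. They satisfy
\begin{equation}\label{eq:psi}
\Psi_Y(x)=0,\qquad (d\Psi_Y)_x=I,\qquad \Psi_{hY}\circ h=\rho(h)\circ\Psi_Y .
\end{equation}

\vspace{.05in}
\noindent\underline{Step 2.} \emph{Averaging along twists.} Choose a continuous function $\varphi:[\ep,\infty)\to[0,1]$ with $\varphi(\ep)=1$ that vanishes on $[2\ep,\infty)$. For $Y\in\wt W$, let $\si$ be the multicurve $\{a\in\A:\ell_a(Y)\le2\ep\}$. Define
\[\Phi_Y=\int_{[0,1]^\si}\exp\Big(-\sum_{a\in\si}t_aL_a\Big)\circ\Psi_{\tw^tY}\;du,
\qquad t_a=k\,\varphi(\ell_a(Y))\,u_a,\]
where $\tw^t$ is the composition of the $\tw_a^{t_a}$. A curve with $\varphi(\ell_a(Y))=0$ has no effect on the integral, so $\Phi_Y$ again depends continuously on $Y$. It satisfies $\Phi_Y(x)=0$ and $\Phi_{hY}\circ h=\rho(h)\circ\Phi_Y$. Its derivative at $x$ is $I$ plus a polynomial, without constant term, in the commuting nilpotent maps $L_a$. In particular this derivative is invertible.

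We claim that
\begin{equation}\label{eq:phi}
\Phi_{\tw_a^rY}(p)=e^{rL_a}\,\Phi_Y(p)\qquad\text{for }Y\in F_a,\ p\in[H_a],\ r\in\R.
\end{equation}
The flow changes neither $\si$ nor the numbers $\varphi(\ell_e(Y))$, and $t_a$ ranges over $[0,k]$. Fix the other variables of integration, and let $Y'$ be the result of twisting $Y$ by them. Since $T_a^k$ fixes $p$, equation \eqref{eq:psi} shows that
\[v(t)=e^{-tL_a}\,\Psi_{\tw_a^tY'}(p)\]
has period $k$. Replacing $Y$ by $\tw_a^rY$ replaces $v(t)$ by $e^{rL_a}v(t+r)$. Averaging over $[0,k]$ proves the claim.

\vspace{.05in}
\noindent\underline{Step 3.} \emph{Moving the basepoint.} For $a\ne c$, the lamination $c$ lies on the edge of $H_a$. We move it to a point where $H_a$ is a hypersurface. For $\delta>0$, define the weighted multicurve
\[s(Y)=c+\delta\sum_{a\in\A}\varphi(\ell_a(Y))\,a.\]
The map $s:\wt W\to\ML$ is continuous and equivariant. On $F_a$ it is invariant under $\tw_a$, it takes values in $H_a$, and it gives $a$ positive weight.

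The set of pairs $(Y,p)$ for which $(d\Phi_Y)_p$ is invertible is open and $G$-invariant, and it contains $\wt W\times\{x\}$. Since $W$ is compact, we can fix $\delta$ so that it contains every pair $(Y,[s(Y)])$.

If $P=\ML\setminus\{0\}$, put $\rho'=\rho$ and $\Theta_Y=\Phi_Y$. If $P=\PML$, let $\rho'$ be the sum of $\rho$ and the trivial representation $\R$, and put
\[\Theta_Y(\la)=\big(\Phi_Y([\la]),\ \log\ell_\la(Y)\big).\]
In both cases, the inverse function theorem with parameters shows that $(Y,\la)\mapsto(Y,\Theta_Y(\la))$ is a homeomorphism from a neighborhood of the graph of $s$ onto an open subset of $V_{\rho'}$. By (L4), the formula
\[f_Y\big(\Delta_Y(\la)-\Delta_Y(s(Y))\big)=\Theta_Y(\la)-\Theta_Y(s(Y))\]
defines an equivariant microbundle isomorphism $f:V_{\cot}\to V_{\rho'}$.

For $Y\in F_a$, let the fiber of $K_a$ be $\Delta_Y(H_a)-\Delta_Y(s(Y))$. Near any point of $F_a$, the multicurve $s(Y)$ is carried by a fixed pants decomposition and gives $a$ positive weight. So (L1) gives condition (a), and also the local flatness in (c).

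Now fix $\la\in H_a$ with $\la\neq0$. The section $Y\mapsto\Delta_Y(\la)$ is invariant under the flow of $a$, by (L3). The section $Y\mapsto\Theta_Y(\la)$ is invariant under this flow over $F_a$, by \eqref{eq:phi} and (L3). Both statements apply in particular to $\la=s(Y)$. This gives condition (b). Applied to $\la\in H_a\cap H_e$, it gives the invariance in (c).
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:point}} This case needs no compactification. Suppose the chart exists for a finite index subgroup $G$ of the stabilizer of $c$. We may assume that $G$ is torsion-free. Let $\eta$ be the microbundle over $\T/G$ defined by the germ of the action at $[c]$. By Lemma \ref{lem:linearize}, it is isomorphic to a flat vector bundle, so $p_1(\eta)=0$.

The maps $\Delta_Y$ and $\la\mapsto([\la],\log\ell_\la(Y))$ identify a neighborhood of the section $d\ell_c$ in $T^*(\T/G)$ with $\eta\oplus\R$. Hence $p_1(T^*(\T/G))=0$.

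On the other hand, this cotangent bundle is the bundle of quadratic differentials. Grothendieck--Riemann--Roch \cite{mumford} gives $\mathrm{ch}_2=B_3(2)\kappa_2/3!=\kappa_2/2$, where $B_3$ is the Bernoulli polynomial. So $p_1=2\,\mathrm{ch}_2=\kappa_2$. The stabilizer of $c$ contains the mapping class group of a surface of genus $g-1\ge7$ with one boundary circle. For this group, degree $4$ is in the stable range \cite{boldsen}, and $\kappa_2$ is stably nonzero \cite{morita}. Rational classes remain nonzero on subgroups of finite index. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:five}} Suppose a finite index subgroup of $\Pi_X$ preserves a $C^1$ structure on $P$. By Lemma \ref{lem:admissible}, so does an admissible subgroup $G$. Propositions \ref{prop:construct} and \ref{prop:compare} give
\[\langle p_1(\wh V_{\cot}),[Z_G]\rangle=\langle p_1(\wh V_{\rho'}),[Z_G]\rangle.\]
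The left side is nonzero by Proposition \ref{prop:cot}. The right side is zero by Proposition \ref{prop:flat}. \qed

\subsection{Proof of Theorem \ref{thm:main}} First suppose $S\ne S_{2,0}$. Then $\xi\ge3$ implies $\chi(S)\le-3$. So the dual graph of a pants decomposition contains a path through three distinct vertices. Delete the two curves on this path. The remaining multicurve is nonempty, and its complement has a component $X\cong S_{0,5}$. A finite index subgroup of $\Mod(S)$ contains a finite index subgroup of $\Pi_X$, so Theorem \ref{thm:five} applies.

For $S=S_{2,0}$, the hyperelliptic involution fixes every measured lamination. The quotient map gives a homeomorphism $\ML(S_{2,0})\cong\ML(S_{0,6})$ that commutes with scaling. It is equivariant for the Birman--Hilden surjection $\Mod(S_{2,0})\to\Mod(S_{0,6})$; see \cite[Section 9.4]{fm}. So this case follows from that of $S_{0,6}$. \qed

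\subsection{Proof of Corollary \ref{cor:sub}} If $g\ge5$, choose $X$ with five complementary components, each of positive genus. Every curve of $\A$ is then separating. So $\Pi_X$ lies in the Johnson kernel, which lies in the Torelli group.

If $g\ge3$, take a pants decomposition whose curves bound discs in the handlebody, and construct $X$ from it as above. Cutting along the discs bounded by $B$ leaves a ball whose boundary contains $X$. So every curve of $\A$ bounds a disc, and $\Pi_X$ lies in the handlebody group. In both cases Theorem \ref{thm:five} applies. \qed

\section{Smoothing and the braid relation}\label{sec:full}

\begin{proof}[Proof of Proposition \ref{prop:full}]
If $\xi=1$, the action is projective and hence smooth. Suppose that $\xi\ge2$ and that $\Mod(S)$ is smoothable.

There is a curve $c$ that bounds a one-holed torus or a disc with three punctures. Let $h_1,h_2$ be the standard Dehn twists, respectively half twists, in this subsurface. They satisfy $h_1h_2h_1=h_2h_1h_2$. Put $R=h_1h_2$. Then $R^3$ fixes $H_c$ pointwise, and either $R^3$ or $R^6$ equals $T_c$. On the curves of the subsurface, $R$ acts with order three and without fixed points.

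Take derivatives at $x=[c]$, and write $dh_i=I+N_i$. By Lemma \ref{lem:unipotent}, each of $N_1$, $N_2$ and $(dR)^3-I$ has rank at most one and square zero. With $\mu=\tr(N_1N_2)$, the braid relation becomes
\[(1+\mu)(N_1-N_2)=0.\]
If $\mu=-1$, the images of $N_1$ and $N_2$ span an invariant plane. On this plane $dR$ has determinant $1$ and trace $2+\mu=1$, so $(dR)^3=-I$ there. This contradicts the rank bound. Hence $N_1=N_2$, and $J=dR$ is unipotent.

We finish with an observation of Shub--Sullivan \cite{ss}. Let $a$ be a curve in the subsurface, and put $p=[c+ta]$ for $t>0$. Then $R^3p=p\ne Rp$, and $p\to x$ as $t\to0$. In a $C^1$ chart at $x$,
\[0=\sum_{j=0}^2\big(R^{j+1}p-R^jp\big)=(I+J+J^2)(Rp-p)+o(|Rp-p|).\]
Since $I+J+J^2$ is invertible, this is impossible for small $t$.
\end{proof}

\end{document}
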